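\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\lii}{\leq_{\mathrm{ii}}}
\newcommand{\lmi}{\leq_{\mathrm{mi}}}
\newcommand{\lit}{\leq_{\mathrm{it}}}

\title{Graphs are wqo by induced immersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every infinite set of finite simple graphs, one graph can be obtained from another by deleting vertices and lifting induced two-edge paths. Hence edge deletion is not needed in the immersion theorem of Robertson and Seymour. For multigraphs, we determine the closed classes that are well-quasi-ordered by induced immersion, and all canonical antichains. We also show that the graphs excluding $H$ as an induced topological minor are well-quasi-ordered by that relation iff $H$ is an induced subgraph of $P_4$ or of the paw.
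\end{abstract}

\section{Introduction}
\label{sec:intro}

A quasi-order $\preceq$ is a \emph{well-quasi-order} (\emph{wqo}) if every infinite sequence $x_0,x_1,\dots$ has two indices $i<j$ with $x_i\preceq x_j$. In a wqo, every downward closed set is defined by finitely many obstructions. The classical examples are due to Higman for words~\cite{Higman} and to Kruskal for trees~\cite{Kruskal}. For the class of all finite graphs, Robertson and Seymour showed that both the minor relation~\cite{GM20} and the immersion relation~\cite{GM23} are wqos.

Most other containment relations have infinite \emph{antichains}, that is, infinite sets of pairwise incomparable graphs. For such a relation, the first question is which graphs $H$ one can exclude in order to get a wqo. The answer is known for induced subgraphs (Damaschke~\cite{Dam}), subgraphs (Ding~\cite{Ding92}), induced minors (B\l{}asiok, Kami\'nski, Raymond and Trunck~\cite{BKRT}) and contractions (Kami\'nski, Raymond and Trunck~\cite{KRTsimple}). Topological minors were treated by Liu and Thomas~\cite{Liu}.

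Each of the subgraph, minor, topological minor and immersion relations has an \emph{induced} version, in which edges may not be deleted. The results above cover the first two induced relations. Here we answer the question for the other two. Induced immersions were introduced by Belmonte, van~'t~Hof and Kami\'nski~\cite{BHK}, who showed that for every fixed $H$ one can test in polynomial time whether a graph contains $H$ in this way. To our knowledge, it was open whether this relation has any infinite antichain of simple graphs.

\emph{Graphs} are finite and simple. \emph{Multigraphs} are finite and may have parallel edges, but no loops. If $uvw$ is a path, to \emph{lift} it is to delete its two edges and add an edge between $u$ and $w$. In a graph, we allow this operation only when $u$ and $w$ are non-adjacent, so that the result is again a graph. A graph $H$ is an \emph{induced immersion} of a graph $G$, written $H\lii G$, if some sequence of vertex deletions and lifts turns $G$ into a graph isomorphic to $H$. In contrast with the other three induced relations, no graph has to be excluded.

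\begin{theorem}\label{t:main}
The class of all graphs is well-quasi-ordered by $\lii$. This remains true when the vertices carry labels from a wqo.
\end{theorem}

Our definition of a lift is the most restrictive one. One may also allow lifting $uvw$ when $uw$ is already an edge, and then either keep or merge the two parallel edges. Both conventions give relations containing $\lii$, so Theorem~\ref{t:main} holds for them too.

For multigraphs, we write $H\lmi G$ if $H$ can be obtained from $G$ by vertex deletions and lifts of arbitrary paths $uvw$ on three distinct vertices, parallel edges being kept. Let $\theta_k$ be the multigraph with two vertices and $k$ edges. It admits no lift, so $\Theta=\{\theta_k : k\geq 1\}$ is an infinite antichain. It is essentially the only one.

\begin{theorem}\label{t:multi}
A $\lmi$-closed class of multigraphs is well-quasi-ordered by $\lmi$ iff it contains only finitely many members of $\Theta$.
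\end{theorem}

Following Ding~\cite{Ding09}, call an antichain $\mathcal{A}$ of a quasi-order \emph{canonical} if the downward closed sets that contain an infinite antichain are exactly those that contain infinitely many members of $\mathcal{A}$.

\begin{corollary}\label{c:canonical}
An antichain $\mathcal{A}$ of $\lmi$ is canonical iff $\Theta\setminus\mathcal{A}$ is finite.
\end{corollary}

A graph $H$ is an \emph{induced topological minor} of a graph $G$, written $H\lit G$, if an induced subgraph of $G$ is isomorphic to a subdivision of $H$. We denote by $P_4$ the path on four vertices. The \emph{paw} is a triangle with one pendant edge.

\begin{theorem}\label{t:itm}
Let $H$ be a graph. The graphs $G$ with $H\not\lit G$ are well-quasi-ordered by $\lit$ iff $H$ is an induced subgraph of $P_4$ or of the paw.
\end{theorem}

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} states the known results that we use. The only deep one is the labeled immersion theorem of~\cite{GM23}. We derive Theorem~\ref{t:main} from it in Section~\ref{sec:lifts}. Section~\ref{sec:anti} deals with the two relations that have infinite antichains, and contains the proofs of Theorem~\ref{t:multi}, Corollary~\ref{c:canonical} and Theorem~\ref{t:itm}.

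\paragraph{Conclusion.}
Together with~\cite{Dam} and~\cite{BKRT}, Theorems~\ref{t:main} and~\ref{t:itm} determine the well-quasi-ordered classes defined by one excluded graph for all four induced relations. Induced immersion is the only one of the four that well-quasi-orders all graphs. In particular, every hereditary class of graphs that is closed under lifting induced paths is defined by finitely many excluded induced immersions, even if it is not closed under edge deletion.

\section{Preliminaries}
\label{sec:prelim}

We write $d_G(v)$ for the degree of a vertex $v$ in $G$, and $G[S]$ for the subgraph induced by $S\subseteq V(G)$. Lifting $uvw$ decreases the degree of $v$ by two and changes no other degree. In particular, lifts never increase degrees.

\begin{definition}
An \emph{immersion} of a multigraph $H$ in a multigraph $G$ consists of an injection $\varphi\colon V(H)\to V(G)$ and of pairwise edge-disjoint paths $(P_e)_{e\in E(H)}$ of $G$, such that $P_e$ joins $\varphi(u)$ to $\varphi(v)$ whenever $e$ has ends $u$ and $v$.
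\end{definition}

The paths may pass through vertices of $\varphi(V(H))$. Once an immersion is fixed, we identify every vertex $v$ of $H$ with $\varphi(v)$.

\paragraph{Labels.}
Let $(Q,\preceq)$ be a quasi-order. A \emph{$Q$-labeled} graph or multigraph $G$ comes with a function $\lambda_G\colon V(G)\to Q$. The relation $\lii$ is extended to labeled graphs by allowing one more operation: replacing a label $q$ by any $q'\preceq q$. An immersion \emph{respects labels} if $\lambda_H(v)\preceq\lambda_G(\varphi(v))$ for every $v\in V(H)$.

\begin{proposition}[Robertson and Seymour~\cite{GM23}]\label{p:rs}
Let $Q$ be a wqo and let $G_0,G_1,\dots$ be $Q$-labeled multigraphs. Then for some $i<j$ there is an immersion of $G_i$ in $G_j$ that respects labels.
\end{proposition}

\paragraph{Products and sequences.}
A quasi-order that is the union of finitely many wqos is a wqo. Cartesian products are ordered coordinatewise. A finite sequence $(x_1,\dots,x_p)$ is below $(y_1,\dots,y_q)$ if there are indices $j_1<\dots<j_p$ with $x_i\preceq y_{j_i}$ for every $i$.

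\begin{proposition}[Higman~\cite{Higman}]\label{p:higman}
The product of two wqos is a wqo, and the finite sequences over a wqo form a wqo.
\end{proposition}

The relations $\lii$ and $\lit$ are compatible with disjoint unions and allow deleting a component. Applying Proposition~\ref{p:higman} to lists of components gives the following standard reduction.

\begin{corollary}\label{c:conn}
For each of $\lii$ and $\lit$, a class of graphs is well-quasi-ordered as soon as the connected components of its members are. For $\lii$, the same holds with labels.
\end{corollary}

\paragraph{Special classes.}
The next three results are only needed for Theorem~\ref{t:itm}.

\begin{proposition}[Kruskal~\cite{Kruskal}]\label{p:kruskal}
For every infinite sequence $T_0,T_1,\dots$ of finite trees, there are $i<j$ such that a subdivision of $T_i$ is isomorphic to a subtree of $T_j$.
\end{proposition}

\begin{proposition}[Damaschke~\cite{Dam}]\label{p:dam}
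The graphs with no induced $P_4$ are well-quasi-ordered by the induced subgraph relation.
\end{proposition}

\begin{proposition}[Olariu~\cite{Olariu}]\label{p:olariu}
A connected graph with no induced paw is triangle-free or complete multipartite.
\end{proposition}

\section{Lifts and well-quasi-ordering}
\label{sec:lifts}

Two obstacles stand between an immersion of $H$ in $G$ and the relation $H\lii G$. First, the paths of the immersion may have chords, which forbid lifts. Second, $G$ may have unwanted edges between vertices of $H$. We begin by showing that chords are harmless.

\begin{lemma}\label{l:path}
Let $P$ be a path of a graph $G$ whose ends $a,b$ are distinct and non-adjacent. Then $(G-E(P))+ab$ can be obtained from $G$ by lifts.
\end{lemma}

\begin{proof}
We use induction on the length of $P$, which is at least two. If it equals two, a single lift suffices. Otherwise, let $c$ be the neighbor of $b$ on $P$ and let $P'=P-b$. This is a path from $a$ to $c$ of length at least two.

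If $ac\notin E(G)$, we replace $P'$ by the edge $ac$ using the induction hypothesis, and then lift $acb$.

If $ac\in E(G)$, we proceed in the opposite order. We first lift $acb$. This leaves $P'$ intact, because $ac\notin E(P')$, and makes $a$ and $c$ non-adjacent. By induction we can now replace $P'$ by $ac$, which restores that edge.
\end{proof}

\begin{lemma}\label{l:cycle}
Let $C$ be a cycle of a graph $G$. If some vertex $y\notin V(C)$ has both a neighbor and a non-neighbor on $C$, then $G-E(C)$ can be obtained from $G$ by lifts.
\end{lemma}

\begin{proof}
Let $c$ be a neighbor and $d$ a non-neighbor of $y$ on $C$. Let $P$ and $P'$ be the two paths of $C$ between $c$ and $d$. By Lemma~\ref{l:path}, we can replace the path formed by $yc$ and $P$ with the edge $yd$. Now $y$ and $c$ are non-adjacent, so we can replace the path formed by $yd$ and $P'$ with the edge $yc$.
\end{proof}

We can now simulate the deletion of an edge at a vertex of large degree. Complete graphs must be excluded, since they admit no lift.

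\begin{lemma}\label{l:edge}
Let $G$ be a graph, let $S\subseteq V(G)$ and let $uv$ be an edge of $G[S]$. Suppose that $u$ has at least five neighbors outside $S$ and that the component of $G$ containing $u$ is not complete. Then lifts turn $G$ into a graph $G'$ with $G'[S]=G[S]-uv$ and $d_{G'}(z)\geq d_G(z)-2$ for every vertex $z$.
\end{lemma}

\begin{proof}
\textit{First case:} some $x\notin S$ is adjacent to exactly one of $u$ and $v$. Then $\{x,u,v\}$ induces a path containing the edge $uv$, and we lift it.

In the remaining cases, $u$ and $v$ have the same set $X$ of neighbors outside $S$, and $|X|\geq 5$.

\smallskip
\noindent\textit{Second case:} $X$ contains two non-adjacent vertices $x$ and $y$. We apply Lemma~\ref{l:path} to the path $xuvy$.

\smallskip
\noindent\textit{Third case:} $X\cup\{u,v\}$ is a clique. Let $K$ be a maximal clique containing it. As the component of $u$ is not complete, some $y\notin K$ has a neighbor $c\in K$. By maximality of $K$, the vertex $y$ also has a non-neighbor $d\in K$.

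Let $z_1,\dots,z_t$ be the distinct elements of $\{u,v,c,d\}$, with $z_1=u$ and $z_2=v$. Since $t\leq 4$, we can choose distinct vertices $x_2,\dots,x_t$ in $X\setminus\{c,d\}$. Then
\[
C=z_1\,z_2\,x_2\cdots z_t\,x_t\,z_1
\]
is a cycle of $G[K]$ through $c$ and $d$, and $uv$ is its only edge with both ends in $S$. Lemma~\ref{l:cycle} allows us to take $G'=G-E(C)$.
\end{proof}

The next lemma shortens all the paths of an immersion while keeping control of the degrees.

\begin{lemma}\label{l:shorten}
Suppose that a graph $H$ with $m$ edges has an immersion in a graph $G$. Then lifts turn $G$ into a graph $G'$ such that
\begin{equation}\label{eq:good}
E(H)\subseteq E(G')\quad\text{and}\quad d_{G'}(s)\geq d_G(s)-2m\ \text{ for every } s\in V(H).
\end{equation}
\end{lemma}

\begin{proof}
Call a path of the immersion \emph{long} if it has at least two edges. We show how to decrease the number of long paths, keeping $\varphi$ fixed and decreasing each degree by at most two. After at most $m$ such steps, \eqref{eq:good} holds.

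Let $e=uv$ be an edge of $H$ such that $P_e$ is long. If $u$ and $v$ are non-adjacent in the current graph, we replace $P_e$ by the edge $uv$ using Lemma~\ref{l:path}. If $uv$ is an edge of the current graph that lies on no path of the immersion, we redefine $P_e$ to be this edge.

Otherwise $uv$ lies on $P_f$ for some $f\neq e$. As $H$ is simple, $P_f$ is long. The union of $P_f-uv$ and $P_e$ is connected, so it contains a path between the ends of $f$. We assign this path to $f$ and the edge $uv$ to $e$. In each case the paths remain edge-disjoint and fewer of them are long.
\end{proof}

Combining these lemmas gives a condition on degrees under which an immersion can be made induced.

\begin{lemma}\label{l:gap}
Let $H$ be a connected graph on $n$ vertices and let $G$ be a connected graph that is not complete. Suppose that $H$ has an immersion in $G$ such that every $s\in V(H)$ satisfies
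\[
d_G(s)=d_H(s)\qquad\text{or}\qquad d_G(s)\geq n^2+5.
\]
Then lifts turn $G$ into a graph $G^*$ with $G^*[V(H)]=H$.
\end{lemma}

\begin{proof}
Let $S=V(H)$ and $m=|E(H)|$. Call $s\in S$ \emph{large} if $d_G(s)\geq n^2+5$. Consider any graph that is obtained from $G$ by lifts and contains $E(H)$. Call one of its edges \emph{unwanted} if it has both ends in $S$ and does not belong to $H$. Since lifts do not increase degrees, a vertex $s$ with $d_G(s)=d_H(s)$ is incident only with edges of $H$ in that graph. Hence both ends of an unwanted edge are large.

Among the sequences of lifts that turn $G$ into a graph satisfying~\eqref{eq:good}, choose a shortest one. Such sequences exist by Lemma~\ref{l:shorten}. Let $G_1$ be the resulting graph. We may assume that $G_1$ has an unwanted edge, as otherwise we are done. Since $H$ is connected, one component $K$ of $G_1$ contains $S$. A large vertex has degree at least $n^2+5-2m\geq n+5$ in $G_1$, so $|V(K)|\geq n+6$.

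We first arrange that $K$ is not complete. Suppose that it is. Then $G_1\neq G$, so the sequence has a last lift, applied to a path $uvw$ of a graph $G_0$. The degrees in $G_0$ are at least those in $G_1$. By minimality of the sequence, $G_0$ therefore misses an edge of $H$, and this edge must be $uw$. Thus $u,w\in S$. The vertex $v$ is not adjacent to $u$ in $G_1$, so $v\notin V(K)$. It follows that $G_0[V(K)]=K-uw$.

Pick $x\in V(K)\setminus S$, and lift $uxw$ in $G_0$ instead of $uvw$. The new graph contains $E(H)$, and the vertices of $S$ have the same degrees in it as in $G_0$. So it satisfies~\eqref{eq:good}. In this graph, $u$ and $x$ are non-adjacent and have a common neighbor in $V(K)$. Hence the component containing $S$ is not complete, and we take this graph as $G_1$.

We now remove the unwanted edges of $G_1$ one at a time with Lemma~\ref{l:edge}. Let us check its hypotheses. There are at most $\binom n2-m$ unwanted edges, and each removal decreases a degree by at most two. Throughout the process, a large vertex therefore has degree at least
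\[
n^2+5-2m-2\left(\binom n2-m\right)=n+5,
\]
and so has at least five neighbors outside $S$. The edges of $H$ are present after every step, so $S$ stays within one component. This component is not complete before the first removal, by the choice of $G_1$. It is not complete afterwards either, because the ends of a removed edge are non-adjacent vertices of $S$. When the process ends, $S$ induces $H$.
\end{proof}

It remains to choose labels that force the degree condition. For a non-decreasing function $f\colon\N\to\N$, define a relation on $\N^2$ by
\[
(d,n)\preceq_f(d',n')\quad\text{iff}\quad n\leq n'\ \text{ and }\ \bigl(d'=d\ \text{ or }\ d'\geq f(n)\bigr).
\]
This is a variant of the well-known order of Rado~\cite{Rado}.

\begin{lemma}\label{l:rado}
The relation $\preceq_f$ is a wqo.
\end{lemma}

\begin{proof}
It is reflexive. Suppose that $(d,n)\preceq_f(d',n')\preceq_f(d'',n'')$. Then $n\leq n''$. If $d''=d'$, then $d''=d$ or $d''\geq f(n)$. Otherwise $d''\geq f(n')\geq f(n)$. Hence $\preceq_f$ is transitive.

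Let $(d_i,n_i)_{i\in\N}$ be a sequence. Passing to a subsequence, we may assume that $(n_i)$ is non-decreasing. If $(d_i)$ is bounded, then $d_i=d_j$ for some $i<j$. If it is not, then $d_j\geq f(n_0)$ for some $j>0$. Either way, some term is below a later one.
\end{proof}

\begin{lemma}\label{l:labels}
Let $Q$ be a wqo, let $f\colon\N\to\N$ be non-decreasing, and let $G_0,G_1,\dots$ be $Q$-labeled multigraphs. Then for some $i<j$ there is an immersion of $G_i$ in $G_j$ that respects labels and in which every $s\in V(G_i)$ satisfies
\[
d_{G_j}(s)=d_{G_i}(s)\qquad\text{or}\qquad d_{G_j}(s)\geq f(|V(G_i)|).
\]
\end{lemma}

\begin{proof}
Give each vertex $v$ of each $G_i$ the label $\bigl(\lambda_{G_i}(v),(d_{G_i}(v),|V(G_i)|)\bigr)$. These labels lie in the product of $Q$ and $(\N^2,\preceq_f)$, which is a wqo by Lemma~\ref{l:rado} and Proposition~\ref{p:higman}. Now apply Proposition~\ref{p:rs}.
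\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $Q$ be a wqo. By Corollary~\ref{c:conn}, it is enough to treat connected $Q$-labeled graphs. We deal separately with those that are complete and those that are not.

A labeled complete graph is determined by a list of its labels. By Proposition~\ref{p:higman}, such graphs are well-quasi-ordered using only vertex deletions and decreases of labels.

Let $G_0,G_1,\dots$ be connected $Q$-labeled graphs, none of them complete. Lemma~\ref{l:labels} with $f(n)=n^2+5$ gives $i<j$ and an immersion of $G_i$ in $G_j$ that respects labels and satisfies the hypothesis of Lemma~\ref{l:gap}. We perform the lifts given by that lemma, delete the vertices outside the image of $V(G_i)$, and decrease the remaining labels. This shows that $G_i\lii G_j$.
\end{proof}

\section{On antichains}
\label{sec:anti}

We start with multigraphs. Here lifts are unrestricted, so only the unwanted edges need attention.

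\begin{lemma}\label{l:mult}
For every $\mu\geq 1$, the multigraphs with at most $\mu$ edges between any two vertices are well-quasi-ordered by $\lmi$.
\end{lemma}

\begin{proof}
Consider an infinite sequence of such multigraphs and apply Lemma~\ref{l:labels} with $f(n)=2\mu n^2$. We obtain an immersion of a term $H$ in a later term $G$. Let $S=V(H)$ and $n=|S|$. Let $U$ be the set of edges of $G[S]$ that lie on no path of the immersion. Both $|E(H)|$ and $|U|$ are at most $\mu\binom n2$.

Let $u$ be an end of an edge of $U$. Then $d_G(u)>d_H(u)$, so $d_G(u)\geq 2\mu n^2$. At most $\mu(n-1)$ edges at $u$ have their other end in $S$, and at most $2|E(H)|\leq\mu n(n-1)$ lie on paths of the immersion. Hence at least $\mu n^2\geq |U|$ edges join $u$ to $V(G)\setminus S$ and lie on no such path.

We can therefore assign to each edge $uv\in U$ a separate edge $ux$ of this kind, and lift $vux$. This removes the edges of $U$ without creating edges inside $S$ and without touching the paths of the immersion. We then lift each of these paths to a single edge and delete $V(G)\setminus S$. The result is $H$.
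\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:multi}]
The condition is necessary because $\Theta$ is an antichain. Conversely, a multigraph with exactly $k$ edges between two of its vertices yields $\theta_k$ by vertex deletions. So a closed class with finitely many members of $\Theta$ has bounded edge multiplicities, and Lemma~\ref{l:mult} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:canonical}]
Every lift or vertex deletion decreases $|V(G)|+|E(G)|$, so a class is well-quasi-ordered by $\lmi$ iff it has no infinite antichain. Theorem~\ref{t:multi} therefore says that $\Theta$ is canonical. No finite antichain is canonical, as an infinite antichain exists. Finally, Kami\'nski, Raymond and Trunck~\cite[Section~4]{KRTbonds} proved, extending observations of Ding~\cite{Ding09}, that if $\mathcal{B}$ is an infinite canonical antichain of a quasi-order, then an infinite antichain $\mathcal{A}$ is canonical iff $\mathcal{B}\setminus\mathcal{A}$ is finite. We apply this with $\mathcal{B}=\Theta$.
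\end{proof}

We turn to induced topological minors, for which we use two antichains. For $n\geq 6$, let $A_n$ be the complement of the cycle $C_n$. For $n\geq 1$, let $R_n$ be obtained from a path $x_0\cdots x_n$ by adding a new common neighbor of $x_{i-1}$ and $x_i$ for each $i\in\{1,\dots,n\}$, and then attaching three leaves to each of $x_0$ and $x_n$. We write $2K_2$ for the disjoint union of two edges.

\begin{lemma}\label{l:antichains}
The sets $\{A_n : n\geq 6\}$ and $\{R_n : n\geq 1\}$ are antichains for $\lit$.
\end{lemma}

\begin{proof}
Every vertex of $A_n$ has exactly two non-neighbors. In a subdivision of $A_m$, a subdividing vertex has at least $m-2\geq 4$ non-neighbors. So $A_m\lit A_n$ implies that $A_m$ is an induced subgraph of $A_n$. Then $C_m$ is an induced subgraph of $C_n$, and $m=n$.

Suppose that $R_n$ contains a subdivision of $R_m$. Counting vertices gives $m\leq n$. Every cycle of $R_n$ is a triangle, so no edge of a triangle of $R_m$ is subdivided. Hence $R_n$ has a path of length $m$ between two vertices of degree at least five. These vertices are $x_0$ and $x_n$, which are at distance $n$. Thus $n\leq m$.
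\end{proof}

\begin{lemma}\label{l:common}
If $H\lit A_p$ and $H\lit R_q$ for some $p\geq 6$ and $q\geq 1$, then $H$ is an induced subgraph of $P_4$ or of the paw.
\end{lemma}

\begin{proof}
Consider the following properties of a graph:
\begin{enumerate}[(i)]
\item every vertex has at most two non-neighbors;
\item no three vertices are pairwise non-adjacent;
\item there is no induced $2K_2$;
\item every cycle is a triangle.
\end{enumerate}
Each of them is inherited by induced subgraphs, and if a graph violates one of them then so do all its subdivisions. The graph $A_p$ satisfies (i), (ii) and (iii), and $R_q$ satisfies (iv). So $H$ satisfies all four.

Suppose that $H$ has at least five vertices. By (i) it has minimum degree at least two, and by (iv) each of its blocks is an edge or a triangle. Then at least two of its blocks contain at most one cutvertex each, and these blocks are triangles. Taking two non-cutvertices from each of two such blocks gives an induced $2K_2$, contrary to (iii).

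Suppose that $H$ has four vertices. It is connected by (i) and (iii). By (iv) it is $P_4$, the paw or $K_{1,3}$, and (ii) excludes $K_{1,3}$. Finally, every graph on at most three vertices that satisfies (ii) is an induced subgraph of the paw.
\end{proof}

\begin{lemma}\label{l:paw}
A connected graph with no induced subdivision of the paw is a tree, a cycle or a complete multipartite graph.
\end{lemma}

\begin{proof}
Let $G$ be such a graph. By Proposition~\ref{p:olariu}, we may assume that $G$ is triangle-free. We may also assume that it is not a tree. Let $C$ be a shortest cycle of $G$, and let $g\geq 4$ be its length. Note that $C$ is induced.

\smallskip
\noindent\textit{First case:} $g\geq 5$. A vertex outside $C$ with two neighbors on $C$ would lie on a cycle of length at most $g/2+2<g$. A vertex outside $C$ with exactly one neighbor on $C$ would induce, together with $C$, a subdivision of the paw. As $G$ is connected, $G=C$.

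\smallskip
\noindent\textit{Second case:} $g=4$. Take a maximal induced complete bipartite subgraph containing $C$, with sides $A$ and $B$. If it is not all of $G$, then by symmetry we may assume that some $x\notin A\cup B$ has a neighbor $a\in A$. Since $G$ is triangle-free, $x$ has no neighbor in $B$. By maximality, $x$ then has a non-neighbor $a'\in A$. The vertices $x,a,a'$ and two vertices of $B$ induce a subdivision of the paw, a contradiction. So $G$ is complete bipartite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:itm}]
Let $\mathcal{G}$ be the class of graphs $G$ with $H\not\lit G$. Suppose that $H$ is an induced subgraph of neither $P_4$ nor the paw. By Lemma~\ref{l:common}, the class $\mathcal{G}$ contains every $A_n$ or every $R_n$. By Lemma~\ref{l:antichains}, it is not well-quasi-ordered.

If $H$ is an induced subgraph of $P_4$, then no member of $\mathcal{G}$ has an induced $P_4$, and Proposition~\ref{p:dam} applies.

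Finally, suppose that $H$ is an induced subgraph of the paw. Then no member of $\mathcal{G}$ has an induced subdivision of the paw. By Lemma~\ref{l:paw} and Corollary~\ref{c:conn}, it suffices to check that $\lit$ well-quasi-orders trees, cycles and complete multipartite graphs. For trees this is Proposition~\ref{p:kruskal}, because a subtree of a tree is an induced subgraph. Cycles form a chain. Complete multipartite graphs have no induced $P_4$, so they are covered by Proposition~\ref{p:dam}.
\end{proof}

\end{document}
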